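\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Numerical Integration in High Dimension: Unmatched Moments and the Curse of Dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract} We determine, up to constants in the exponent, how many function values a deterministic rule needs to integrate infinitely smooth functions over the $p$-dimensional unit cube. If all partial derivatives are bounded by one, the number is exponential in $p$, which proves a conjecture of Wo\'zniakowski from 2003. If all directional derivatives are bounded by one, it is $\exp\{\Theta(\sqrt p\log p)\}$. Both statements are cases of one theorem covering a range of smoothness scales. For slowly varying integrands we also find the exact limit of the minimal error between consecutive powers of $p$. Finally, we show that the $L_q$-discrepancy suffers from the curse of dimensionality for every $1\le q<\infty$, even with weights of arbitrary sign. The proofs expand a kernel by moment order and identify the orders that no rule of a given size can match.
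\\
\textbf{Keywords:} Curse of dimensionality; Discrepancy; Kernel method; Numerical integration.

\section{Introduction}
Approximating an integral from finitely many values of the integrand is a basic task in statistics and numerical analysis. Random sampling works in any dimension, but its guarantee concerns one integrand at a time. A deterministic rule that is accurate over a whole class can be far more expensive. When the number of nodes needed for a fixed accuracy is exponential in the dimension $p$, the problem is said to suffer from the curse of dimensionality. This happens for Lipschitz functions \citep{sukharev} and for functions with any fixed number of bounded derivatives \citep{hnuwa,hnuwb}.

Infinite smoothness has been harder to understand. \citet{woz} conjectured that integration is not polynomially tractable on the class of functions whose partial derivatives of all orders are bounded by one; see also Open Problem 2 of \citet{nw08}. \citet{woj} showed that the cost cannot be bounded independently of $p$, and \citet{nw09} proved the curse for uniform approximation on the same class. For the smaller class with all directional derivatives bounded by one, \citet{hnu} showed that the cost of integration is subexponential. We know of no earlier superpolynomial lower bound for integration on either class.

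A parallel question concerns the normalized $L_q$-discrepancy. The number of nodes needed is linear in $p$ for $q=\infty$ \citep{hnww} and exponential for $q=2$ \citep{nw01}. \citet{np23} proved the curse for $q=2j/(2j-1)$, $j=1,2,\ldots$. For nonnegative weights it was extended to $1<q<\infty$ by \citet{np24} and to $q=1$ by \citet{dick}. The last two arguments rely on positivity. To our knowledge the case of signed weights has remained open for general $q$, and in particular for $q=1$.

Our results across smoothness scales take up a theme from two-sample testing. \citet{yz} applied Taylor expansions to isotropic kernels, split the distance between two distributions by moment order, and showed that the size of the sample relative to powers of $p$ decides which orders a test can detect. We ask instead which orders an optimally placed and weighted sample can \emph{match}. The findings, collected in Table \ref{tb1}, are the following. First, for slowly varying integrands, rules with between $p^l$ and $p^{l+1}$ nodes resolve the moments up to order $2l+1$ and no further, and the minimal error has an explicit limit. Second, each of our smoothness classes has an effective order $m$, and the logarithm of the cost is of order $m\log(ep/m)$. This proves Wo\'zniakowski's conjecture in the stronger form of the curse, and gives the order for the directional class. Third, the anchored and the extreme $L_q$-discrepancy suffer from the curse for all finite $q\ge1$ and all real weights.

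\begin{table}[t]
\centering\footnotesize
\caption{Problems, relevant moment orders, and the number of nodes needed for a fixed accuracy.}\label{tb1}
\medskip
\begin{tabular}{lll}
Problem & Moment order & Number of nodes\\ \hline
directional derivatives at scale $L=\Theta(p^{-1/2})$ & bounded & polynomial in $p$\\
directional derivatives bounded by one & $\sqrt p$ & $\exp\{\Theta(\sqrt p\log p)\}$\\
partial derivatives at scale $L$, $p^{-1/2}\ll L\le1$ & $pL^2$ & $\exp[\Theta\{pL^2\log(e/L)\}]$\\
partial derivatives bounded by one & $p$ & $\exp\{\Theta(p)\}$\\
$L_q$-discrepancy with real weights, $1\le q<\infty$ & $p$ & $\exp\{\Theta(p)\}$
\end{tabular}
\end{table}

The closest methods bound quadrature errors by means of squares. The square of a polynomial vanishing at the nodes was used by \citet{stroud} and \citet{sw}, and squares of kernels by \citet{vyb20} and \citet{hknv}. Our work departs from these in three respects: (i) we sum the squares of an orthonormal basis of the functions vanishing at the nodes, which gives an integrand that is close to its maximum on most of the cube; (ii) we control all its derivatives in the supremum norm, using a Taylor truncation of the kernel's feature map for the directional class; (iii) for the discrepancy we replace the spectral argument by a lower bound on rank under entrywise $L_1$ perturbations. The sum in (i) is the squared power function of kernel interpolation, and its connection with eigenvalues goes back to \citet{mw}. Our upper bounds adapt the Taylor algorithms of \citet{vyb14} and \citet{hnuwb}. As in \citet{nr}, symmetry reduces the number of nodes.

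The common message is that signed weights can cancel mass but cannot raise rank. The moment matrix of an $n$-point rule has rank at most $n$, whereas the corresponding matrix of the uniform distribution is spread over many more directions.

We write $\|\cdot\|$ for the Euclidean or Hilbert norm, $\|\cdot\|_\infty$ for the supremum norm on the cube, and $D_\theta$ for the derivative in direction $\theta$. For a multi-index $\alpha$, the symbols $|\alpha|$, $\alpha!$, $x^\alpha$ and $\partial^\alpha$ have their usual meaning. For $S\subset\{1,\ldots,p\}$, put $x_S=\prod_{i\in S}x_i$. The falling factorial is $(r)_k=r(r-1)\cdots(r-k+1)$. Asymptotic notation refers to $p\to\infty$.

\section{Preliminaries}
Let $D=[-1/2,1/2]^p$. It has unit volume and lies in the ball of radius $R=\sqrt p/2$. For a class $\cF$ of functions on $D$, the minimal error and the cost are
\[
e(n,\cF)=\inf_{x_j\in D,\ w_j\in\mathbb R}\ \sup_{f\in\cF}\bigg|\int_Df-\sum_{j=1}^nw_jf(x_j)\bigg|,\qquad
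n(\varepsilon,\cF)=\min\{n:e(n,\cF)\le\varepsilon\}.
\]
We study two classes, indexed by a scale $L>0$:
\begin{align*}
\cP_p(L)&=\{f\in C^\infty(D):\|\partial^\alpha f\|_\infty\le L^{|\alpha|}\text{ for all }\alpha\in\mathbb N_0^p\},\\
\cD_p(L)&=\{f\in C^\infty(D):\|D_\theta^kf\|_\infty\le L^k\text{ for all }k\ge0\text{ and }\|\theta\|=1\}.
\end{align*}
Both have initial error one. The class in Wo\'zniakowski's conjecture is $\cP_p(1)$, and the class of \citet{hnu} is $\cD_p(1)$, up to a translation of the cube.

If $f\in\cF$ vanishes at the nodes of a rule, that rule has error at least $\int_Df$. All our lower bounds for these classes are obtained in this way. They therefore also hold for adaptive and nonlinear deterministic algorithms: such an algorithm cannot distinguish $f$ from $-f$ when $f$ vanishes at the nodes it selects for the zero function.

\section{Minimal errors for smooth integrands}
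\subsection{Kernel expansions and two basic bounds}
The Gaussian kernel has the expansion
\begin{equation}\label{eq:exp}
e^{-s\|x-y\|^2/2}=e^{-s\|x\|^2/2}e^{-s\|y\|^2/2}\sum_{j\ge0}\frac{s^j}{j!}\langle x^{\otimes j},y^{\otimes j}\rangle .
\end{equation}
On the diagonal $x=y$, the terms are Poisson probabilities with mean $s\|x\|^2$, which is about $sp/12$ on most of $D$. The term of order $j$ has rank $\binom{p+j-1}{j}$. Thus a rule should be unable to reproduce the orders that carry most of the kernel unless $n$ is comparable to their rank.

To make this precise, let $\varphi$ be a smooth map from $D$ to a real separable Hilbert space. Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of its moment operator $M_\varphi=\int_D\varphi\otimes\varphi$. By Ky Fan's principle,
\begin{equation}\label{eq:kyfan}
t_n(\varphi):=\sum_{i>n}\mu_i=\min_\Pi\int_D\|\Pi\varphi(x)\|^2dx,
\end{equation}
where $\Pi$ runs over the orthogonal projections whose null space has dimension at most $n$.

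\begin{lemma}\label{lem:lower}
Given nodes $x_1,\ldots,x_n$, let $\Pi$ project onto the orthogonal complement of $\varphi(x_1),\ldots,\varphi(x_n)$, and put $f=\|\Pi\varphi\|^2$. Then $f$ vanishes at the nodes and $\int_Df\ge t_n(\varphi)$. Moreover:

\textup{(a)} if $\|\partial^\alpha\varphi\|\le(L/2)^{|\alpha|}$ on $D$ for all $\alpha$, then $e(n,\cP_p(L))\ge t_n(\varphi)$;

\textup{(b)} if $\|D_\theta^k\varphi\|\le(L/2)^k$ on $D$ for all $k\ge0$ and unit $\theta$, then $e(n,\cD_p(L))\ge t_n(\varphi)$.
\end{lemma}

In the other direction, only the even Taylor coefficients of an integrand contribute to its integral. Define
\[
N_l=\#\Big\{\gamma\in\mathbb Z^p:\sum_i|\gamma_i|\le l\Big\}\le2^l\binom{p+l}{l}.
\]

\begin{lemma}\label{lem:upper}
For every integer $l\ge0$,
\[
e(N_l,\cD_p(L))\le\frac{L^{2l+2}}{(2l+2)!}\int_D\|x\|^{2l+2}dx,\qquad
e(N_l,\cP_p(L))\le\sum_{j>l}\frac{(pL^2/24)^j}{j!}.
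\]
\end{lemma}

\subsection{Exact limits at polynomial sample orders}
Suppose first that $L$ is of order $p^{-1/2}$, so that integrands vary on the scale of the distance between two typical points. This is the bandwidth scale considered by \citet{yz}. A single term of (\ref{eq:exp}) then determines the answer.

\begin{theorem}\label{thm:poly}
Fix $0<\lambda\le2$ and an integer $l\ge0$. If $n\ge N_l$ and $n=o(p^{l+1})$, then
\[
e\big(n,\cD_p(\lambda/\sqrt p)\big)\longrightarrow\frac{(\lambda^2/12)^{l+1}}{(2l+2)!}\quad\text{as }p\to\infty.
\]
\end{theorem}

Since $N_l=O(p^l)$, the error is a staircase in $\log n/\log p$. For $l=0$, no rule with $o(p)$ nodes is asymptotically better than one evaluation at the centre of the cube.

\subsection{Sharp complexity based on higher-order Taylor series}
For larger $L$, the relevant order grows with $p$. Define the \emph{effective order}
\[
m=pL^2\ \text{ for }\cF=\cP_p(L),\qquad m=L\sqrt p\ \text{ for }\cF=\cD_p(L).
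\]

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for either class and $1\le m\le p$:

\textup{(a)} if $\log n\le c\,m\log(ep/m)$, then $e(n,\cF)\ge1-C/m$;

\textup{(b)} if $\log n\ge5\,m\log(ep/m)$, then $e(n,\cF)\le2^{-m}$.

\noindent Consequently, for each $\varepsilon\in(0,1)$ there is $m_0(\varepsilon)$ such that
\[
c\,m\log(ep/m)\le\log n(\varepsilon,\cF)\le6\,m\log(ep/m)\quad\text{whenever }m_0(\varepsilon)\le m\le p.
\]
\end{theorem}

Part (a) says that, below the threshold and for large $m$, the best rule is hardly better than returning zero. For $\cP_p(L)$ we apply Lemma \ref{lem:lower} to a product of cosine kernels. For $\cD_p(L)$ we use (\ref{eq:exp}) with $s$ of order $m/p$. The derivatives of the Gaussian feature map grow too fast at orders far above $m$. Truncating its Taylor series at order $\lfloor m/4\rfloor$ removes those derivatives while changing the map very little on $D$; see Section \ref{secB1} in the Appendix.

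\section{Tractability analysis}
\subsection{When does the curse of dimensionality occur?}
For the partial derivative class there is an explicit bound, valid in every dimension.

\begin{corollary}\label{cor:woz}
For all $p\ge1$, $0<L\le1$ and $0<\varepsilon<1$,
\[
n(\varepsilon,\cP_p(L))\ge(1-\varepsilon)\Big\{\frac12+\frac{\sin(L/2)}{L}\Big\}^{-p}.
\]
In particular, $n(\varepsilon,\cP_p(1))\ge(1-\varepsilon)\,1.021^p$.
\end{corollary}

This proves Wo\'zniakowski's conjecture. It also shows that the curse persists for every fixed scale $L$, however small.

\subsection{When is the cost subexponential?}
Theorem \ref{thm:main} gives necessary and sufficient conditions when the scale varies with the dimension.

\begin{corollary}\label{cor:tract}
Fix $\varepsilon\in(0,1)$, and let $\cF_p$ be either class, with effective order $m_p\le p$.

\textup{(a)} $n(\varepsilon,\cF_p)$ is bounded by a polynomial in $p$ if and only if $m_p=O(1)$.

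\textup{(b)} $\log n(\varepsilon,\cF_p)=o(p)$ if and only if $m_p=o(p)$.

\textup{(c)} $\log n(\varepsilon,\cD_p(1))=\Theta(\sqrt p\log p)$.
\end{corollary}

Both classes thus have polynomial cost at fixed accuracy exactly up to $L=O(p^{-1/2})$. Beyond that point they separate. Exponential cost sets in at $L=\Theta(1)$ for partial derivatives, but only at $L=\Theta(\sqrt p)$ for directional derivatives. By (c), the weak tractability established by \citet{hnu} cannot be upgraded to polynomial, quasi-polynomial or uniform weak tractability.

\section{Impact of signed weights on the discrepancy}\label{sec:disc}
In this section the nodes lie in $[0,1]^p$. We consider two families of intervals $B(t)$, with Lebesgue measure $\sigma$ on the parameter $t$. In the \emph{anchored} family, $B(t)=[0,t)$ with $0\le t\le1$. In the \emph{extreme} family, $B(t)=[a,b)$ with $t=(a,b)$ and $0\le a<b\le1$. For real weights $w_j$, define
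\[
\Delta(t_1,\ldots,t_p)=\sum_{j=1}^nw_j1\{x_j\in B(t_1)\times\cdots\times B(t_p)\}-\prod_{i=1}^p|B(t_i)|.
\]
The normalized $L_q$-discrepancy is
\[
\mathrm{disc}_q=H^{-p/q}\|\Delta\|_{L_q(\sigma^{\otimes p})},\qquad H=\int|B(t)|^q\,d\sigma(t),
\]
so that the empty rule has discrepancy one.

\begin{theorem}\label{thm:disc}
For either family and each $1\le q<\infty$, there is $\rho=\rho_q>0$ such that, for all $p\ge1$ and $0<\varepsilon<1$, every rule with real weights and $\mathrm{disc}_q\le\varepsilon$ satisfies
\[
n\ge\frac{(1-\varepsilon)^4}{144}\Big(1+\frac{\rho^2}{4}\Big)^p.
\]
For the anchored family one may take $\rho_q=2q^2/\{(3q+1)(4q+3)^2\}$. In particular, $\rho_1=1/98$.
\end{theorem}

Exponential growth is the correct order. Independent uniform nodes with weights $1/n$ have $|\Delta|\le1$ and $E(\Delta^2)\le1/n$. Hence some rule has $\mathrm{disc}_q\le H^{-p/q}n^{-1/\max(q,2)}$.

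The proof again arranges moments by order. Given a function $u$ on $[0,1]$ and a signed measure $\nu$ on the cube, consider the matrix indexed by $y,z\in\{-1,1\}^p$ with entries
\[
\int\prod_{i=1}^p\{1+y_iu(x_i)\}\{1+z_iu(x_i)\}\,d\nu(x)
=\sum_{S,T}y_Sz_T\int\prod_{i\in S}u(x_i)\prod_{i\in T}u(x_i)\,d\nu(x).
\]
If $\nu$ has $n$ atoms, this matrix has rank at most $n$. If $\nu$ is a product probability measure under which each $u(x_i)$ has mean zero and variance $\rho<1$, the matrix is
\[
K(y,z)=\prod_{i=1}^p(1+\rho y_iz_i)=\sum_{j=0}^p\rho^j\sum_{|S|=j}y_Sz_S.
\]
This is a multiple of a Gaussian kernel on the hypercube, and its term of order $j$ has rank $\binom pj$. For a suitable $u$, the discrepancy bounds the average entrywise distance between the two matrices. A spectral bound does not control this distance from below, so we use the following lemma.

\begin{lemma}\label{lem:rank}
Let $0<\rho<1$. If a real matrix $W$ of rank at most $n$ satisfies
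\[
4^{-p}\sum_{y,z}|K(y,z)-W(y,z)|\le\varepsilon<1,
\]
then $n\ge(1-\varepsilon)^4(1+\rho^2/4)^p/144$.
\end{lemma}

Its proof selects a random submatrix, in the manner of Shannon's random coding argument. For mixtures with nonnegative weights, lower bounds of this type belong to the theory of common information \citep{wyner}. Here no sign condition is imposed on $W$ or on its factors.

\section{Discussion}
Two questions remain. First, the constants in our exponents do not match. In particular, the base in Theorem \ref{thm:disc} is very close to one, and much better bases are available for nonnegative weights. It would be interesting to find the exact exponential rates and to decide whether signed weights improve them. Second, Theorem \ref{thm:poly} is limited to $\lambda\le2$, and it does not give the limit when $n$ is a small fixed multiple of $p^{l+1}$. Its proof provides a lower bound in that window, but we do not have a matching rule.

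\begin{appendices}
\counterwithin{lemma}{section}

\section{Some useful results}
\begin{lemma}\label{lem:tensor}
Let $\varphi(x)=\phi(x_1)\otimes\cdots\otimes\phi(x_p)$, where $\|\phi\|\equiv1$. Let $1-\delta$ be the largest eigenvalue of $\int_{-1/2}^{1/2}\phi\otimes\phi$. Then $t_n(\varphi)\ge1-n(1-\delta)^p$. If $0<\delta\le1/e$ and $n\le\delta^{-p\delta/4}$, then also $t_n(\varphi)\ge1-8/(p\delta)$.
\end{lemma}
\begin{proof}
Let $\nu_0=1-\delta\ge\nu_1\ge\cdots$ be the univariate eigenvalues. They sum to one, so $\nu_a\le\delta$ for $a\ge1$. The eigenvalues of $M_\varphi$ are the products $\nu_{\alpha_1}\cdots\nu_{\alpha_p}$. These sum to one and are at most $(1-\delta)^p$, which gives the first claim.

The products form the distribution of a random multi-index whose number of nonzero entries is binomial with parameters $p$ and $\delta$. By Chebyshev's inequality, the multi-indices with fewer than $p\delta/2$ nonzero entries have total mass at most $4/(p\delta)$. Every other product is at most $\delta^{p\delta/2}$. The $n$ largest eigenvalues therefore sum to at most
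\[
\frac4{p\delta}+n\delta^{p\delta/2}\le\frac4{p\delta}+e^{-p\delta/4}\le\frac8{p\delta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:identity}
If an $N\times N$ real matrix $V$ has rank at most $n$, then $\sum_{a,b}|(I-V)_{ab}|\ge N-n$.
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the null space of $V$. Then $\mathrm{tr}\{(I-V)P\}=\mathrm{tr}(P)\ge N-n$, and every entry of $P$ has absolute value at most one.
\end{proof}

\section{Technical details}
\subsection{Taylor truncation of the Gaussian feature map}\label{secB1}
Fix an integer $1\le J\le p$, and put $s=J/(15p)$ and $\xi=e^{-J/2}$. For $z\in\mathbb C^p$, define
\[
\varphi(z)=\exp\Big(-\frac s2\sum_iz_i^2\Big)\Big(\frac{s^{|\alpha|/2}z^\alpha}{\sqrt{\alpha!}}\Big)_{\alpha\in\mathbb N_0^p}.
\]
This is an entire map into $\ell^2$, with $\|\varphi(z)\|=\exp(s\|\mathrm{Im}\,z\|^2)$. At real arguments it is real, and $\langle\varphi(x),\varphi(y)\rangle$ is the kernel (\ref{eq:exp}). Let $\varphi_J$ be its Taylor polynomial at zero of total degree $J$.

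\begin{lemma}\label{lem:trunc}
The following statements hold.

\textup{(a)} For $x\in D$, $k\ge0$ and unit $\theta$, we have $\|D_\theta^k\varphi_J(x)\|\le(1+\xi)(J/R)^k$.

\textup{(b)} $t_n(\varphi_J)\ge t_n(\varphi)-2\xi$.

\textup{(c)} The map $\varphi$ has the form in Lemma \ref{lem:tensor}, with $J/360\le p\delta\le J/180$.
\end{lemma}
\begin{proof}
Let $z\in\mathbb C^p$ with $\|z\|\le2R=\sqrt p$. For complex $\zeta$ with $|\zeta|=e$, we have $\|\varphi(\zeta z)\|\le\exp(e^2sp)\le e^{J/2}$. By Cauchy's estimate in $\zeta$, the homogeneous term of degree $j$ has norm at most $e^{J/2-j}$ at $z$. Summing over $j>J$ gives
\begin{equation}\label{eq:rem}
\|\varphi(z)-\varphi_J(z)\|\le\xi\qquad(\|z\|\le2R).
\end{equation}

(a) The derivative vanishes for $k>J$, so suppose $k\le J$. Apply Cauchy's estimate to (\ref{eq:rem}) on the disc $\{x+\zeta\theta:|\zeta|\le R\}$. This yields
\[
\|D_\theta^k(\varphi-\varphi_J)(x)\|\le\xi\,k!\,R^{-k}\le\xi(J/R)^k.
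\]
Differentiating the kernel $k$ times in each argument gives
\[
\|D_\theta^k\varphi(x)\|^2=s^k(2k-1)!!\le(sk)^k\le(J/R)^{2k}.
\]
The first inequality is the arithmetic--geometric mean inequality. Adding the two bounds proves (a).

(b) For any orthogonal projection $\Pi$ and $x\in D$, we have $\|\Pi\varphi(x)\|\le1$. Hence (\ref{eq:rem}) implies $\|\Pi\varphi_J(x)\|^2\ge\|\Pi\varphi(x)\|^2-2\xi$. Now use (\ref{eq:kyfan}).

(c) The product form is immediate from the definition. The nonzero univariate eigenvalues are those of the integral operator with kernel $e^{-s(x-y)^2/2}$ on $[-1/2,1/2]$. Let $X,Y$ be independent and uniform on this interval, so that $E\{(X-Y)^2\}=1/6$. Testing the operator on the constant function gives
\[
1-\delta\ge E\{e^{-s(X-Y)^2/2}\}\ge1-s/12.
\]
Its Hilbert--Schmidt norm, together with $e^{-v}\le1-v/2$ for $0\le v\le1$, gives
\[
(1-\delta)^2\le E\{e^{-s(X-Y)^2}\}\le1-s/12.
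\]
Thus $s/24\le\delta\le s/12$.
\end{proof}

\subsection{Positive representations for the two interval families}
In the setting of Section \ref{sec:disc}, define
\[
h(x)=\int1\{x\in B(t)\}\,|B(t)|^{q-1}d\sigma(t).
\]
Since $\int_0^1h=H$, the measure $d\pi=h\,dx/H$ is a probability measure.

\begin{lemma}\label{lem:rep}
For either family there are a bounded function $u$ on $[0,1]$ and nonnegative functions $\kappa_{yz}$, $y,z\in\{-1,1\}$, such that:

\textup{(i)} $\int u\,d\pi=0$ and $\rho:=\int u^2d\pi\in(0,1)$;

\textup{(ii)} $h(x)\{1+yu(x)\}\{1+zu(x)\}=\int1\{x\in B(t)\}\kappa_{yz}(t)\,d\sigma(t)$ for all $x\in[0,1]$;

\textup{(iii)} $\frac14\sum_{y,z}\kappa_{yz}(t)=|B(t)|^{q-1}$.

\noindent For the anchored family, $\rho$ has the value given in Theorem \ref{thm:disc}.
\end{lemma}
\begin{proof}
\emph{Anchored family.} Here $h=v/q$, where $v(x)=1-x^q$. The beta integral $\int_0^1v^j=\prod_{i=1}^j\{iq/(iq+1)\}$ shows that, under $\pi$, the mean and variance of $v$ are
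\[
\bar v=\frac{2q}{2q+1},\qquad \frac{2q^2}{(2q+1)^2(3q+1)}.
\]
Put $\eta=1/(3-\bar v)=(2q+1)/(4q+3)$ and $u=\eta(v-\bar v)$. Then (i) holds with the stated $\rho$.

Let $\kappa_{yz}$ be minus the derivative of $h(1+yu)(1+zu)$. Then (ii) holds because $h(1)=0$. Property (iii) holds because the average of $(1+yu)(1+zu)$ over $y,z$ is one.

It remains to check the sign. Write $\tilde u=u+2\eta v=\eta(3v-\bar v)$. The chain rule gives
\[
\kappa_{yz}(t)=t^{q-1}\times
\begin{cases}
(1+u)(1+\tilde u),&y=z=1,\\
(1-u)(1-\tilde u),&y=z=-1,\\
1-u\tilde u,&y\ne z,
\end{cases}
\]
with $u$ and $\tilde u$ evaluated at $t$. Since $0\le v\le1$ and $0<\bar v<1$, we have $|u|\le1$ and $|\tilde u|\le1$. All three expressions are therefore nonnegative.

\emph{Extreme family.} Here
\[
h(x)=\frac{1-x^{q+1}-(1-x)^{q+1}}{q(q+1)},
\]
which is smooth and positive on $(0,1)$ and symmetric about $1/2$. Let $u=\eta u_0$, where $u_0$ is a nonzero $C^1$ function supported in $[1/3,2/3]$ and antisymmetric about $1/2$. Then (i) holds for small $\eta>0$.

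Every $C^1$ function $g$ supported in $[1/3,2/3]$ satisfies
\[
-4\iint1\{a\le x<b\}1\{a\le1/4\}\,g'(b)\,da\,db=4\min(x,1/4)\,g(x)=g(x).
\]
Apply this to $g=hu$ and $g=hu^2$. It follows that (ii) and (iii) hold with
\[
\kappa_{yz}(a,b)=(b-a)^{q-1}-4\cdot1\{a\le1/4\}\big\{(y+z)(hu)'(b)+yz\,(hu^2)'(b)\big\}.
\]
The second term is $O(\eta)$ uniformly, and it vanishes unless $b-a\ge1/12$. Hence $\kappa_{yz}\ge0$ for sufficiently small $\eta$, depending only on $q$.
\end{proof}

\section{Proofs of lemmas, theorems and corollaries}
\begin{proof}[Proof of Lemma \ref{lem:lower}]
The function $f$ vanishes at the nodes by construction, and $\int_Df\ge t_n(\varphi)$ by (\ref{eq:kyfan}). Under the hypothesis of (a), Leibniz's rule gives
\[
|\partial^\alpha f|\le\sum_{\beta\le\alpha}\binom\alpha\beta\|\partial^\beta\varphi\|\,\|\partial^{\alpha-\beta}\varphi\|\le2^{|\alpha|}(L/2)^{|\alpha|}=L^{|\alpha|}.
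\]
Thus $f\in\cP_p(L)$, which proves (a). The same computation with $D_\theta^k$ proves (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Consider the functional
\[
A_l(f)=\sum_{|\beta|\le l}\frac{\partial^{2\beta}f(0)}{(2\beta)!}\int_Dx^{2\beta}dx.
\]
A monomial with an odd exponent integrates to zero. So $A_l(f)$ is the integral of the Taylor polynomial of $f$ of degree $2l+1$.

Replace $\partial^{2\beta}f(0)$ by the central difference quotient of step $\tau$, obtained by taking $\beta_i$ second differences in coordinate $i$. This quotient uses only the nodes $\tau\gamma$ with $\gamma\in\mathbb Z^p$ and $|\gamma_i|\le\beta_i$. It is an average of $\partial^{2\beta}f$ over the box $\prod_i[-\beta_i\tau,\beta_i\tau]$.

Partial derivatives of each fixed order are uniformly bounded on both classes; for $\cD_p(L)$ this follows by polarization. As $\tau\to0$, the resulting rule with $N_l$ nodes therefore converges to $A_l$ uniformly over either class. Hence
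\[
e(N_l,\cF)\le\sup_{f\in\cF}\Big|\int_Df-A_l(f)\Big|.
\]

For $f\in\cD_p(L)$, the Taylor remainder at $x$ is at most $(L\|x\|)^{2l+2}/(2l+2)!$. This proves the first bound.

For $f\in\cP_p(L)$, the Taylor series converges to $f$ absolutely and uniformly on $D$. Induction on $b$ gives $4^b(2b+1)!\ge24^b\,b!$. Consequently
\[
\Big|\int_Df-A_l(f)\Big|\le\sum_{|\beta|>l}\prod_{i=1}^p\frac{L^{2\beta_i}}{4^{\beta_i}(2\beta_i+1)!}
\le\sum_{|\beta|>l}\frac{(L^2/24)^{|\beta|}}{\beta!}=\sum_{j>l}\frac{(pL^2/24)^j}{j!}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Put $r=l+1$ and $L=\lambda/\sqrt p$. By the law of large numbers and bounded convergence, $p^{-r}\int_D\|x\|^{2r}dx\to12^{-r}$. Lemma \ref{lem:upper} then gives the upper bound.

For the lower bound, take $\varphi(x)=\sqrt{r!}\,(x_S)_{|S|=r}$. Its entries are the coordinates of $x^{\otimes r}$ along an orthonormal family of symmetric tensors. It follows that $\|D_\theta^k\varphi\|\le(r)_kR^{r-k}$ on $D$.

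Let $f$ be the function in Lemma \ref{lem:lower}. It is a polynomial of degree at most $2r$. For $k\le2r$, Leibniz's rule and Vandermonde's identity give
\[
|D_\theta^kf|\le\sum_{j=0}^k\binom kj(r)_j(r)_{k-j}R^{2r-k}=(2r)_kR^{2r-k}.
\]
Since $LR=\lambda/2\le1$, the function $g=L^{2r}f/(2r)!$ satisfies
\[
|D_\theta^kg|\le L^k\frac{(LR)^{2r-k}}{(2r-k)!}\le L^k.
\]
Thus $g\in\cD_p(L)$.

The monomials $x_S$ are orthogonal on $D$, so $M_\varphi$ is $r!\,12^{-r}$ times the identity in dimension $\binom pr$. Therefore
\[
e(n,\cD_p(L))\ge\frac{(\lambda^2/12)^r}{(2r)!}\cdot\frac{r!}{p^r}\bigg\{\binom pr-n\bigg\}.
\]
The second factor tends to one when $n=o(p^r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We divide the argument into three parts and take $c=1/11520$.

\textbf{Part 1: lower bound for $\cP_p(L)$.} Here $L\le1$, because $m\le p$. Let
\[
\varphi(x)=\bigotimes_{i=1}^p\big(\cos(Lx_i/2),\ \sin(Lx_i/2)\big).
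\]
Then $\|\partial^\alpha\varphi\|=(L/2)^{|\alpha|}$, so Lemma \ref{lem:lower}(a) applies. The univariate moment matrix is $\mathrm{diag}(1-\delta,\delta)$, where
\begin{equation}\label{eq:delta}
\delta=\frac12-\frac{\sin(L/2)}L\in\Big[\frac{L^2}{50},\frac{L^2}{48}\Big].
\end{equation}
Thus $p\delta\ge m/50$ and $\delta\le m/(ep)$. The hypothesis of (a) now implies $n\le\delta^{-p\delta/4}$. Lemma \ref{lem:tensor} gives $e(n,\cP_p(L))\ge1-400/m$.

\textbf{Part 2: lower bound for $\cD_p(L)$.} By taking $C\ge8$, we may assume $m\ge8$. Use Section \ref{secB1} with $J=\lfloor m/4\rfloor$, so that $m/8\le J\le m/4$ and $J/R\le L/2$.

By Lemma \ref{lem:trunc}(a), the map $\varphi_J/(1+\xi)$ satisfies the hypothesis of Lemma \ref{lem:lower}(b). By Lemma \ref{lem:trunc}(c), we have $p\delta\ge m/2880$ and $\delta\le m/(ep)$. The hypothesis of (a) again implies $n\le\delta^{-p\delta/4}$. Lemmas \ref{lem:trunc}(b) and \ref{lem:tensor} then give
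\[
e(n,\cD_p(L))\ge\frac{1-8/(p\delta)-2\xi}{(1+\xi)^2}\ge1-\frac8{p\delta}-4\xi\ge1-\frac Cm,
\]
since $\xi\le e^{-m/16}$.

\textbf{Part 3: upper bounds.} Take $l=\lceil m\rceil\le\min(2m,p)$. Then
\[
\log N_l\le l\log\{2e(p+l)/l\}\le2m\log(4ep/m)\le5m\log(ep/m),
\]
so $n\ge N_l$ under the hypothesis of (b). We apply Lemma \ref{lem:upper} together with $j!\ge(j/e)^j$.

For $\cD_p(L)$, we have $L\|x\|\le m/2$ on $D$. The error is thus at most
\[
\frac{(m/2)^{2l+2}}{(2l+2)!}\le(e/4)^{2m}\le2^{-m}.
\]
For $\cP_p(L)$, it is at most $\sum_{j>l}(e/24)^j\le2^{-m}$.

The final assertion follows by choosing $m_0(\varepsilon)\ge1$ such that $1-C/m_0>\varepsilon$ and $2^{-m_0}\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:woz}]
Use the map in Part 1 above and the first bound in Lemma \ref{lem:tensor}. They give $e(n,\cP_p(L))\ge1-n(1-\delta)^p$, with $\delta$ as in (\ref{eq:delta}). For $L=1$, we have $1/(1-\delta)=1/\{1/2+\sin(1/2)\}>1.021$.
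\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tract}]
Both classes increase with $L$. For large $p$, the upper bound of Theorem \ref{thm:main} therefore holds with $m=\max\{m_p,m_0(\varepsilon)\}$. This proves sufficiency in (a) and (b).

Suppose $m_p\to\infty$ along a subsequence. Considering separately $m_p\le\sqrt p$ and $m_p>\sqrt p$, we find
\[
\frac{m_p\log(ep/m_p)}{\log p}\ge\min\Big(\frac{m_p}2,\frac{\sqrt p}{\log p}\Big)\to\infty
\]
along that subsequence. The lower bound of Theorem \ref{thm:main} then rules out polynomial cost. If $m_p/p$ is bounded away from zero along a subsequence, the same bound shows that $p^{-1}\log n(\varepsilon,\cF_p)$ is too. This proves necessity. Part (c) is the case $m=\sqrt p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
Write $E_0$ for the uniform average over $(y,z)$. We have $E_0(K)=1$, and hence $E_0|W|\le2$. Also $n\ge1$, since $\varepsilon<1$.

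Fix $A>0$ and put $N=\lceil\sqrt{nA}\rceil$. Draw independent pairs $(y^a,z^a)$, $a=1,\ldots,N$, from the probability mass function $4^{-p}K$. Both marginals of this distribution are uniform. Define
\[
V_{ab}=\frac{1\{K(y^a,z^a)\ge A\}}{K(y^a,z^a)}\,W(y^a,z^b).
\]
The matrix $V$ is obtained from $W$ by selecting rows and columns and rescaling rows. Its rank is therefore at most $n$.

On the diagonal,
\[
E|1-V_{aa}|\le E_0(K1\{K<A\})+E_0|K-W|\le\sqrt A\,\beta^p+\varepsilon,
\]
where $\beta=(\sqrt{1+\rho}+\sqrt{1-\rho})/2$ and we used $E_0(\sqrt K)=\beta^p$.

For $a\ne b$, the vectors $y^a$ and $z^b$ are independent and uniform. Hence $E|V_{ab}|\le E_0|W|/A\le2/A$.

Take expectations in Lemma \ref{lem:identity} and divide by $N$. This gives
\[
1-\varepsilon\le\sqrt A\,\beta^p+\frac nN+\frac{2(N-1)}A\le\sqrt A\,\beta^p+3\sqrt{n/A}.
\]
The choice $A=3\sqrt n\,\beta^{-p}$ yields $(1-\varepsilon)^4\le144\,n\beta^{2p}$. Finally,
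\[
\beta^2=\frac{1+\sqrt{1-\rho^2}}2\le1-\frac{\rho^2}4\le\Big(1+\frac{\rho^2}4\Big)^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Take $u$, $\rho$ and $\kappa_{yz}$ from Lemma \ref{lem:rep}. For $y,z\in\{-1,1\}^p$, put
\[
F_{yz}(x)=H^{-p}\prod_{i=1}^ph(x_i)\{1+y_iu(x_i)\}\{1+z_iu(x_i)\},\qquad W(y,z)=\sum_{j=1}^nw_jF_{yz}(x_j).
\]
For each node, $F_{yz}(x_j)$ is a function of $y$ times a function of $z$. So $W$ has rank at most $n$, whatever the signs of the weights.

By property (i), the integral of $F_{yz}$ over $[0,1]^p$ equals $K(y,z)$. By property (ii) and Fubini's theorem,
\[
W(y,z)-K(y,z)=H^{-p}\int\Delta(t)\prod_{i=1}^p\kappa_{y_iz_i}(t_i)\,d\sigma^{\otimes p}(t).
\]
Take absolute values and average over $(y,z)$. The functions $\kappa_{yz}$ are nonnegative, so property (iii) and H\"older's inequality give
\begin{align*}
4^{-p}\sum_{y,z}|W(y,z)-K(y,z)|
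&\le H^{-p}\int|\Delta(t)|\prod_{i=1}^p|B(t_i)|^{q-1}d\sigma^{\otimes p}(t)\\
&\le H^{-p}H^{p(1-1/q)}\|\Delta\|_{L_q(\sigma^{\otimes p})}=\mathrm{disc}_q\le\varepsilon.
\end{align*}
Lemma \ref{lem:rank} completes the proof.
\end{proof}
\end{appendices}

\end{document}
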